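\documentclass[11pt]{article}
\usepackage{fullpage,times}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{The Oracle Complexity of Quadratic Finite Sums in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many individual gradients are needed to minimize an average of $n$ convex quadratics on $\R^d$. First, we show that $\tO(n+d)+O(n\ln(1/\epsilon))$ gradients suffice, however ill-conditioned the problem is. The same procedure implements a Newton-type step for non-quadratic individuals with $\tO(n+d)$ gradients rather than $nd$. Next, we prove matching lower bounds for arbitrary randomized algorithms. For condition number $\kappa$, the complexity is
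$n\min\{d,\ln(1/\epsilon)\}+\min\{d,\sqrt{n\kappa}\ln(1/\epsilon)\}$,
up to powers of $\ln(nd)$. Thus accelerated variance reduction is optimal on quadratics essentially until the second term reaches $d$, and not beyond. Lastly, we show that the additive dependence on $n$ and $d$ requires both randomness and an adaptive choice of the individual functions. Without either one, $\Omega(nd)$ gradients are needed.
\end{abstract}

\section{Introduction}

Many estimation tasks reduce to the finite sum problem
\begin{align}\label{eq:fs}
\min_{w\in\R^d}F(w):=\frac1n\sum_{i=1}^n f_i(w),
\end{align}
with convex individual functions $f_i$. An algorithm accesses them through an \emph{incremental oracle}, which returns $f_i(w)$ and $\nabla f_i(w)$ for a chosen pair $(i,w)$. A point $w$ is an $\epsilon$-solution if $F(w)-F^*\le\epsilon(F(0)-F^*)$. The \emph{oracle complexity} of a class of problems is the least number of calls with which some algorithm finds an $\epsilon$-solution, with probability at least $2/3$, on every member of the class. Our main subject is the quadratic case,
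\begin{align}\label{eq:quad}
f_i(w)=\tfrac12w^\top A_iw-b_i^\top w,\qquad A_i\succeq0,\qquad F^*>-\infty .
\end{align}
A problem has condition number $\kappa$ if all $f_i$ are $L$-smooth and $\mu$-strongly convex with $L/\mu\le\kappa$. The symbols $\tO$ and $\tilde\Theta$ hide powers of $\ln(2nd)$ and nothing else.

One way to solve (\ref{eq:quad}) is to ignore the sum. Conjugate gradients stops after at most $d$ full gradients, and $n(d+1)$ calls reveal $F$ outright. This cost does not depend on conditioning, but it is multiplicative in $n$ and $d$.

Variance-reduction methods \cite{SLB17,SZ13,JZ13} exploit the sum instead. Their accelerated versions \cite{AZ18,LZ18} use
\begin{align}\label{eq:vr}
O\big((n+\sqrt{n\kappa})\ln(1/\epsilon)\big)
\end{align}
calls, whatever the dimension.

Two kinds of lower bound support the optimality of (\ref{eq:vr}). The bound of Woodworth and Srebro \cite{WS16} covers all randomized algorithms, but uses non-quadratic functions in a dimension polynomially larger than the number of calls. The bounds of Arjevani and Shamir \cite{AS16} and of Arjevani \cite{A17} use quadratics and hold for any number of calls. They cover only \emph{oblivious} linear methods, whose coefficients and indices ignore the oracle's answers. Neither kind tells us what an unrestricted algorithm can do once it makes more than $d$ calls.

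We answer this question for quadratics. For $n\ge2$, $\kappa\ge2$ and $\epsilon$ below an absolute constant, the oracle complexity is
\begin{align}\label{eq:main}
\tilde\Theta\Big(n\min\{d,\ln(1/\epsilon)\}+\min\{d,\sqrt{n\kappa}\ln(1/\epsilon)\}\Big).
\end{align}
The main new ingredient is the upper bound. At polynomial accuracy, an average of $d$ quadratics on $\R^d$ costs $\tO(d)$ calls, about as much as a single quadratic.

The closest earlier algorithms come from spectral sparsification. When the $A_i$ have rank one, leverage score sampling yields a preconditioner \cite{CLMMPS15,AKKLNS20}. For general $A_i$, one can keep $\tO(d)$ of the matrices \cite{CHS16} and learn each of them in full. This leads to about $n+d^2$ calls, which is no better than $nd$ when $n\le d$. Our procedure combines three known ideas: randomized Nystr\"om approximation \cite{FTU23}, alternating between removing a heavy part and subsampling the rest \cite{K14}, and bootstrapping from a random half of the data \cite{CLMMPS15}. On the lower bound side, the case $n=1$ is treated in \cite{BHSW20,DEM26,S26}. We use the Wishart instance of \cite{BHSW20} and the direct sum arrangement of \cite{WS16}.

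The results appear in the following order.
\begin{itemize}
\item In Sections \ref{sec:scheme} and \ref{sec:upper}, we approximate $\sum_iA_i$ within a constant factor using $\tO(n+d)$ calls, and deduce the upper bound in (\ref{eq:main}).
\item In Section \ref{sec:newton}, we apply this to non-quadratic individuals. Each step of a damped Newton method then costs $\tO(n+d)$ first-order calls.
\item In Sections \ref{sec:kappa} and \ref{sec:eps}, we prove the lower bound in (\ref{eq:main}) for all randomized algorithms.
\item In Sections \ref{sec:obl} and \ref{sec:det}, we show that $nd$ cannot be replaced by $n+d$ if the indices are chosen obliviously, or if the algorithm is deterministic.
\end{itemize}
We count oracle calls only. Our algorithm uses exact arithmetic and polynomially many operations on $d\times d$ matrices. We do not determine the complexity of general smooth convex sums in fixed dimension.

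\section{The Importance of Choosing the Individual}\label{sec:alg}

An individual of low rank is cheap to learn, but it may be indispensable. An individual of high rank is expensive to learn, but few such individuals can be indispensable at once. A single $A_i$ may mix both behaviors at many scales. We therefore peel off the dominant part of each individual, discard half of the individuals, and repeat.

\subsection{Deflating and Halving}\label{sec:scheme}

After $n$ calls at the origin, each further call gives one product $A_iv$. Write $A_\cJ=\sum_{i\in\cJ}A_i$ and $A=A_{[n]}$. For $M\succeq0$ and $C\succ0$, define the effective dimension
\[
d_C(M):=\tr\big(M(M+C)^{-1}\big).
\]
It equals $\sum\lambda/(1+\lambda)$ over the eigenvalues of $C^{-1/2}MC^{-1/2}$. Hence it is at most $d$, it is non-decreasing in $M$ and non-increasing in $C$, and
\begin{align}\label{eq:scale}
d_{tC}(M)\le d_C(M)/t\qquad(0<t\le1).
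\end{align}

Fix a known matrix $B_0\succ0$ and $\delta\in(0,1)$, and set
\[
\Lambda=\lceil2\log_2(8nd/\delta)\rceil,\qquad \eta=1/(100\Lambda^3).
\]
Lemma \ref{lem:deflate} in Appendix \ref{app}, with $\beta=4^{-\Lambda}$, provides a routine $\textsc{Deflate}(M,C)$ that accesses $M$ through products. It always returns a matrix $N$ with $0\preceq N\preceq M$. It achieves $M-N\preceq C$ except with probability $4^{-\Lambda}$, and it uses $O(\Lambda(1+d_C(M)))$ products in expectation.

\begin{center}
\begin{tabular}{ll}
\textbf{Scheme 1}&\textsc{Deflate and Halve}\\
\hline
\textbf{Given}& a set $\cJ\subseteq[n]$ and a guide $C\succ0$\\
\textbf{Set}& $B=B_0$, \ $\cI=\cJ$, \ $R_i=A_i$ for $i\in\cJ$\\
\textbf{Iterate}& for $j=0,\dots,\Lambda-1$\\
&\quad for each $i\in\cI$: \ $N\leftarrow\textsc{Deflate}(R_i,\eta2^{-j}C)$, \ $B\leftarrow B+2^jN$, \ $R_i\leftarrow R_i-N$\\
&\quad remove each element of $\cI$ independently with probability $1/2$\\
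\textbf{Return}& $B$\\
\hline
\end{tabular}
\end{center}

Each $R_i$ is $A_i$ minus a known matrix, so a product with it costs one call. Also, $0\preceq R_i\preceq A_i$ at all times.

We first bound the cost. An index $i\in\cJ$ reaches phase $j$ with probability $2^{-j}$. By (\ref{eq:scale}), its expected cost in that phase is then $O(\Lambda(1+2^jd_C(A_i)/\eta))$. Summing over $i$ and $j$, the expected number of products is
\begin{align}\label{eq:cost}
O\Big(\Lambda|\cJ|+\Lambda^5\sum_{i\in\cJ}d_C(A_i)\Big).
\end{align}

Next, let $M=B_0+A_\cJ$. We claim that
\begin{align}\label{eq:correct}
C\preceq\tfrac32M\quad\Longrightarrow\quad \tfrac12M\preceq B\preceq\tfrac32M\ \text{ with probability at least }1-3nd\,2^{-\Lambda}.
\end{align}
Let $M_j=B+2^j\sum_{i\in\cI}R_i$, evaluated at the start of phase $j$, so that $M_0=M$. The deflations in phase $j$ leave this expression unchanged. The halving gives
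\[
M^{-1/2}(M_{j+1}-M_j)M^{-1/2}=\sum_{i\in\cI}\varsigma_iX_i,\qquad X_i=2^jM^{-1/2}R_iM^{-1/2},
\]
with independent uniform signs $\varsigma_i$.

Suppose that $\|M^{-1/2}M_jM^{-1/2}-I\|\le j/(2\Lambda)$ and that the deflations of phase $j$ succeed. Then $0\preceq X_i\preceq\frac32\eta I$ and $\sum_iX_i\preceq\frac32I$, so $\sum_iX_i^2\preceq3\eta I$. For symmetric matrices with $\|\sum_iX_i^2\|\le v$, we have $\Prb(\|\sum_i\varsigma_iX_i\|\ge t)\le2de^{-t^2/(2v)}$ \cite[Theorem 4.1]{T12}. Hence the increment has norm at most $1/(2\Lambda)$ except with probability $2de^{-4\Lambda}$, which continues the induction.

Finally, $\cI$ is empty after the last phase except with probability $n2^{-\Lambda}$, and in that case $B=M_\Lambda$. The total failure probability is at most $n\Lambda4^{-\Lambda}+2d\Lambda e^{-4\Lambda}+n2^{-\Lambda}\le3nd\,2^{-\Lambda}$. This proves (\ref{eq:correct}).

\subsection{No Dependence on the Condition Number}\label{sec:upper}

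We need a guide that is small enough for (\ref{eq:correct}) and large enough for (\ref{eq:cost}). A random half of the individuals supplies one.

Let $\cJ_0=[n]$. For $l<\Lambda$, let $\cJ_{l+1}$ keep each element of $\cJ_l$ independently with probability $1/2$. Write $Q_l=B_0+A_{\cJ_l}$. Set $C_\Lambda=B_0$, and for $l=\Lambda-1,\dots,0$ let $C_l$ be the output of Scheme 1 on the set $\cJ_l$ with guide $C_{l+1}$.

Let $\cE$ be the event that $\frac12Q_l\preceq C_l\preceq\frac32Q_l$ for every $l$. This holds for $l=\Lambda$ when $\cJ_\Lambda$ is empty. Since $Q_{l+1}\preceq Q_l$, it passes from $l+1$ to $l$ by (\ref{eq:correct}). Therefore
\[
\Prb(\cE)\ge1-(3\Lambda+1)nd\,2^{-\Lambda}\ge1-\delta .
\]

When $C_{l+1}\succeq\frac12Q_{l+1}$, we have $d_{C_{l+1}}(A_i)\le2d_{Q_{l+1}}(A_i)$ by (\ref{eq:scale}). We bound the sum of these quantities by the symmetry argument of \cite{CLMMPS15}. Condition on $\cJ_l$ and fix $i\in\cJ_l$. Then
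\[
d_{Q_{l+1}}(A_i)\le\tr\big(A_i(B_0+A_{\cJ_{l+1}\cup\{i\}})^{-1}\big).
\]
The right-hand side is independent of whether $i\in\cJ_{l+1}$. Its expectation thus equals $2\,\E[\mathbf 1_{i\in\cJ_{l+1}}\tr(A_iQ_{l+1}^{-1})]$. Summing over $i$ gives
\[
\E\sum_{i\in\cJ_l}d_{Q_{l+1}}(A_i)\le2\,\E\,d_{B_0}(A_{\cJ_{l+1}})\le2d_{B_0}(A).
\]
We now add (\ref{eq:cost}) over the $\Lambda$ levels, use $\sum_l\E|\cJ_l|\le2n$, and output $B=2C_0$. This yields the following.

\begin{lemma}\label{lem:prec}
Given $B_0\succ0$, $\delta\in(0,1)$ and product access to $A_1,\dots,A_n\succeq0$, one can compute a matrix $B$ with the following properties. On an event $\cE$ of probability at least $1-\delta$,
\[
B_0+A\preceq B\preceq3(B_0+A).
\]
The number $T$ of products satisfies $\E[T\mathbf 1_\cE]=O(n\Lambda+d_{B_0}(A)\Lambda^6)$.
\end{lemma}

It remains to find some $B_0\preceq A$. For each $i$ in turn, multiply $A_i$ by independent Gaussian vectors until the answer lies in the span $U$ of all earlier answers. This takes at most $n+d$ products. Almost surely, $U$ ends up containing the range of every $A_i$.

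Let $X_i$ collect the vectors used for $A_i$, and let $P_i$ be the orthogonal projection onto the range of $A_i^{1/2}X_i$. The matrix
\[
B_0=\sum_iA_iX_i(X_i^\top A_iX_i)^+X_i^\top A_i=\sum_iA_i^{1/2}P_iA_i^{1/2}
\]
is known, satisfies $B_0\preceq A$, and has range $U$. Since $F$ is bounded below, it is constant along $U^\perp$. We may therefore work inside $U$, where $B_0\succ0$.

Lemma \ref{lem:prec} with $\delta=1/20$ now gives $A\preceq B\preceq6A$. By Markov's inequality, stopping at twenty times the bound on $\E[T\mathbf 1_\cE]$ adds at most $1/20$ to the failure probability. Starting from $0$, we iterate
\[
w\leftarrow w-B^{-1}\textstyle\sum_i\nabla f_i(w).
\]
The eigenvalues of $I-B^{-1}A$ lie in $[0,5/6]$. So each step costs $n$ calls and multiplies $F(w)-F^*$ by at most $25/36$. We have proved the main upper bound.

\begin{theorem}\label{thm:upper}
There is a randomized algorithm which, for every problem of the form (\ref{eq:quad}), finds an $\epsilon$-solution with probability at least $9/10$ using
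\[
O\big(n\ln(2nd/\epsilon)+d\ln^6(2nd)\big)
\]
oracle calls. It is given only $n$, $d$ and $\epsilon$.
\end{theorem}

If the objective includes a known regularizer $\frac\mu2\|w\|^2$, we may take $B_0=n\mu I$ instead. The factor $d$ in the second term then becomes the effective dimension $d_{\mu I}(\nabla^2F)$.

\subsection{Newton Steps from Individual Gradients}\label{sec:newton}

Suppose now that each $f_i$ is convex with an $L_2$-Lipschitz Hessian, $L_2>0$, and that $F$ is $\mu$-strongly convex. Fix $w$, and write $H_i=\nabla^2f_i(w)$ and $H=\nabla^2F(w)$. Finite differences give products with $H_i$ only approximately. We absorb the error in a small random perturbation.

A GOE matrix is a symmetric matrix whose entries on and above the diagonal are independent centered Gaussians, with variance $2$ on the diagonal and $1$ above it. Rotation invariance and induction give the following standard fact (see, e.g., \cite{SAR18}).
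\begin{itemize}
\item[($*$)] Suppose a GOE matrix is multiplied by adaptively chosen vectors spanning $V$. Given the answers, its compression to $V^\perp$ is a GOE matrix on $V^\perp$.
\end{itemize}

Let $\tilde A_i=H_i+\mu I+\tau G_i$ with independent GOE matrices $G_i$. Choose $\tau>0$ so small that $\max_i\|\tau G_i\|\le\mu$ with probability at least $1-\delta$.

We simulate products with $\tilde A_i$. By linearity, it suffices to treat a unit vector $v$ orthogonal to the span $V$ of the earlier queries to $\tilde A_i$. The component of $\tilde A_iv$ in $V$ is known by symmetry. Let $P$ project onto $V^\perp$. By ($*$), the other component is conditionally Gaussian, with mean $P(H_i+\mu I)v$ and covariance $\tau^2(P+vv^\top)$. We sample from this law with $H_iv$ replaced by
\[
\big(\nabla f_i(w+hv)-\nabla f_i(w)\big)/h .
\]
The mean moves by at most $L_2h/2$, so the law changes by at most $L_2h/\tau$ in total variation. There are at most $nd$ such queries. With $h=\delta\tau/(ndL_2)$, the simulated and exact runs can be coupled to agree with probability at least $1-\delta$.

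Apply Lemma \ref{lem:prec} to the $\tilde A_i$ with $B_0=n\mu I$, and divide the output by $n$. Since $H\succeq\mu I$, with probability at least $1-3\delta$ we obtain a matrix $\hat H$ with
\[
H\preceq\hat H\preceq12H .
\]

The rest is the usual analysis of damped Newton steps. Put $\chi=L_2/\mu^{3/2}$, $g=\nabla F(w)$, $\theta^2=g^\top\hat H^{-1}g$ and $\lambda^2=g^\top H^{-1}g$. Then $\theta^2\le\lambda^2\le12\theta^2$. For $t=1/(1+\chi\theta)$, Taylor's theorem gives
\[
F(w-t\hat H^{-1}g)\le F(w)-t\theta^2+\frac{t^2\theta^2}2+\frac{\chi t^3\theta^3}6\le F(w)-\frac{\theta^2}{2(1+\chi\theta)} .
\]
If $\chi\lambda\ge3/8$, then $\chi\theta>1/10$, and the decrease is at least $\chi^{-2}/220$.

Otherwise, consider $u$ with $r=(u^\top Hu)^{1/2}\le3/(2\chi)$. Taylor's theorem gives $F(w+u)\ge F(w)-\lambda r+r^2/4$, which exceeds $F(w)$ at $r=3/(2\chi)$. By convexity the minimizer lies in this region, so $F(w)-F^*\le\lambda^2$. The decrease is then at least $(F(w)-F^*)/48$.

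Let $K$ be the resulting bound on the number of steps. Taking $\delta=1/(60K)$ and applying Markov's inequality to the total cost gives the following.

\begin{theorem}\label{thm:newton}
Let the $f_i$ be convex with $L_2$-Lipschitz Hessians, let $F$ be $\mu$-strongly convex, and let $\Delta\ge F(0)-F^*$. Given these parameters, an $\epsilon$-solution can be found with probability at least $9/10$ using $O(K(n+d)\ln^6(2ndK))$ first-order oracle calls, where
\[
K=\big\lceil220L_2^2\Delta/\mu^3\big\rceil+\big\lceil48\ln(1/\epsilon)\big\rceil .
\]
\end{theorem}

The smoothness parameter $L$ does not appear. When $n\ge d$, a Newton-type step thus costs as many calls as a full gradient, up to logarithms. This complements \cite{AS17}, where second-order information is shown to give no improvement for a broad class of finite sum methods in high dimension.

\section{Lower Bounds}\label{sec:lower}

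We now show that each term of (\ref{eq:main}) is necessary. We then show that Theorem \ref{thm:upper} needs both adaptivity and randomness. Unless stated otherwise, algorithms are arbitrary and randomized. Throughout, $\epsilon\le e^{-28}$.

\subsection{Framework}\label{sec:frame}

The bound $\Omega(n)$ is immediate. Take $f_i(w)=\frac12\|w\|^2-\mathbf 1_{i=i^*}\varsigma w_1$, with a uniform index $i^*$ and a uniform sign $\varsigma$. An $\epsilon$-solution must satisfy $\varsigma w_1>0$. With at most $n/10$ calls, this happens with probability at most $0.55$.

Our main building block is the random quadratic
\[
\phi(x)=\tfrac12x^\top Mx-x_1,\qquad M=WW^\top,
\]
where $W$ is an $m\times(m+s)$ standard Gaussian matrix and $2\le s\le m$. Its extreme singular values satisfy, for absolute constants $c,c'>0$ and all $t>0$ \cite{RV09,DS01},
\begin{align*}
\Prb\big(s_{\min}(W)\le t(\sqrt{m+s}-\sqrt{m-1})\big)&\le(c't)^{s+1}+e^{-cm},\\
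\Prb\big(s_{\max}(W)\ge\sqrt{m+s}+\sqrt m+t\big)&\le e^{-t^2/2}.
\end{align*}
Hence there are absolute constants $m_0\ge16$ and $c_1\in(0,1]$ such that, for $m\ge m_0$, the event
\begin{align}\label{eq:spec}
\lambda I\preceq M\preceq9mI,\qquad \lambda:=c_1s^2/m,
\end{align}
has probability at least $1/2$. We call $\phi$, conditioned on (\ref{eq:spec}), a \emph{block}.

Put $c_2=9/c_1$. Given $m\ge m_0$ and $\kappa\ge c_2n$, choose
\[
s=\max\Big\{2,\Big\lceil m\sqrt{c_2n/\kappa}\Big\rceil\Big\},\qquad
k=\Big\lfloor\min\Big\{\frac m2,\frac{m\ln(1/\epsilon)}{28s}\Big\}\Big\rfloor .
\]
Then $s\le m$ and $k\ge1$, and moreover
\begin{align}\label{eq:param}
\frac{9m}{\lambda/n}\le\kappa,\qquad k=\Omega\Big(\min\big\{m,\sqrt{\kappa/n}\,\ln(1/\epsilon)\big\}\Big).
\end{align}

Conditioning on (\ref{eq:spec}) at most doubles the expectation of a non-negative variable. So Lemma \ref{lem:wishart} in Appendix \ref{app} and Markov's inequality give two facts about a block. First,
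\begin{align}\label{eq:init}
\E[\phi(0)-\phi^*]\le1/(s-1).
\end{align}
Second, for any algorithm with output $\hat x$,
\begin{align}\label{eq:lucky}
\Prb\big(\text{it uses fewer than $k$ products and }\phi(\hat x)-\phi^*\le\rho\big)\le\frac1{100},\qquad \rho:=\frac{\sqrt\epsilon}{400(s+1)} .
\end{align}
We call the event in (\ref{eq:lucky}) \emph{lucky}. Our assumption on $\epsilon$ ensures that
\begin{align}\label{eq:ratio}
\rho/4>25\epsilon/(s-1).
\end{align}

\subsection{Accelerated Variance Reduction is Optimal up to $d$ Calls}\label{sec:kappa}

If $d<m_0n$, then $\Omega(n)$ already includes $\Omega(d)$. Otherwise, let $m=\lfloor d/n\rfloor$. Split $w$ into $n$ groups $w^1,\dots,w^n$ of $m$ coordinates each, and a remainder $w^0$. Draw independent blocks $\phi_1,\dots,\phi_n$ and set
\[
f_i(w)=\phi_i(w^i)-\frac\lambda2\|w^i\|^2+\frac\lambda{2n}\|w\|^2 .
\]
Each $f_i$ is $9m$-smooth and $(\lambda/n)$-strongly convex, so the problem has condition number $\kappa$ by (\ref{eq:param}). Also,
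\[
nF(w)=\sum_i\phi_i(w^i)+\frac\lambda2\|w^0\|^2 .
\]

A call to $f_i$ can be answered with one product with the matrix of $\phi_i$. Treating the other blocks as part of the algorithm's randomness, (\ref{eq:lucky}) applies to each block. So with probability at least $0.96$, fewer than $n/4$ blocks are lucky.

Suppose the algorithm makes at most $nk/2$ calls. Then at least $n/2$ blocks receive fewer than $k$ of them. Hence, with probability at least $0.96$, its output satisfies $F(\hat w)-F^*\ge\rho/4$. By (\ref{eq:init}), $F(0)-F^*\le25/(s-1)$ with probability at least $0.96$. By (\ref{eq:ratio}), the algorithm fails with probability at least $0.92$. Together with (\ref{eq:param}), this proves the following.

\begin{theorem}\label{thm:kappa}
For $\kappa\ge c_2n$, the oracle complexity of quadratic finite sums with condition number $\kappa$ is
\[
\Omega\big(n+\min\{d,\sqrt{n\kappa}\ln(1/\epsilon)\}\big).
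\]
\end{theorem}

In this range of $\kappa$, the bound (\ref{eq:vr}) is therefore optimal on quadratics, up to a constant factor, whenever $\sqrt{n\kappa}\ln(1/\epsilon)\le d$. By Theorem \ref{thm:upper}, this requirement on the dimension cannot be substantially weakened.

\subsection{A Tight Lower Bound in Terms of the Accuracy}\label{sec:eps}

It remains to explain the term $n\ln(1/\epsilon)$. Let $n,d\ge2$ and $\nu=50nd$. With independent GOE matrices $G_i$, set
\[
f_i(w)=\tfrac12w^\top A_iw-w_1,\qquad A_i=I+G_i/\nu .
\]
Since $\E\sum_i\|G_i\|_F^2\le2nd^2$, the event $\cG=\{\frac23I\preceq A_i\preceq\frac43I\text{ for all }i\}$ has probability at least $0.99$. On $\cG$ the problem has condition number $2$. Its minimizer is $x=H^{-1}e_1$, where $H=\frac1n\sum_iA_i$.

Consider an algorithm that makes $T\le nd/6$ calls. At any moment, let $V_i$ be the span of the points at which $f_i$ has been queried. Call $i$ \emph{light} if $f_i$ has received at most $d/3$ calls. More than $n/2$ indices are light at all times.

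Lemma \ref{lem:anti} in Appendix \ref{app} shows that $x$ cannot be located much better than it is located by any one $V_j$. We apply it to every light index $j$ on the following occasions:
\begin{itemize}
\item just before each call $(i,w)$ that leaves $i$ light, with $V=V_i+\operatorname{span}(w)$;
\item at the end, with $V=\operatorname{span}(\hat w)$.
\end{itemize}
In each case $\dim V+\dim V_j<d$. There are at most $n(T+1)\le\nu^2$ applications. So with probability at least $0.98$, the event $\cG$ holds and, on all these occasions,
\begin{align}\label{eq:step}
\dist(x,V)\ge\nu^{-13}\dist(x,V_j).
\end{align}

Let $D$ be the minimum of $\dist(x,V_i)$ over the light indices. Initially $D=\|x\|$. During any $\lfloor n/2\rfloor$ consecutive calls, some light index $j$ is not queried. By (\ref{eq:step}) with this $j$, these calls reduce $D$ by a factor of at most $\nu^{13}$. There are at most $3T/n+1$ such stretches. One more use of (\ref{eq:step}), for the output, gives
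\[
\|\hat w-x\|\ge\nu^{-13(3T/n+2)}\|x\|,\qquad\text{and so}\qquad
\frac{F(\hat w)-F^*}{F(0)-F^*}\ge\frac12\nu^{-26(3T/n+2)} .
\]
We combine this with the bound $\Omega(n)$, which also covers $d=1$.

\begin{theorem}\label{thm:eps}
For $n\ge2$, the oracle complexity of quadratic finite sums with condition number $2$ is
\[
\Omega\Big(n+n\min\Big\{d,\frac{\ln(1/\epsilon)}{\ln(2nd)}\Big\}\Big).
\]
\end{theorem}

In particular, computing the exact minimizer takes $\Omega(nd)$ calls. The saving in Theorem \ref{thm:upper} is available only for approximate solutions.

For $\kappa<c_2n$, the second term of (\ref{eq:main}) is at most a constant times the first. So Theorems \ref{thm:kappa} and \ref{thm:eps} give the lower bound in (\ref{eq:main}) for every $\kappa\ge2$. The upper bound is the best of Theorem \ref{thm:upper}, the bound (\ref{eq:vr}), and $n(d+1)$.

\begin{corollary}
For all $n\ge2$, $d\ge1$, $\kappa\ge2$ and $\epsilon\le e^{-28}$, the oracle complexity of quadratic finite sums with condition number $\kappa$ is given by (\ref{eq:main}).
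\end{corollary}

\subsection{No Adaptive Indices, No Additive Complexity}\label{sec:obl}

Suppose that the sequence of $T$ indices is drawn independently of the oracle's answers. The query points may still depend on the answers in any way. This covers uniform sampling, cyclic passes and random reshuffling.

If $d<m_0$, the bound $\Omega(n)$ suffices. Otherwise, some index $i$ is queried at most $T/n$ times in expectation. Draw a single block with $m=d$, and set
\[
f_i(w)=\phi(w)-\frac\lambda2\|w\|^2+\frac\lambda{2n}\|w\|^2,\qquad f_j(w)=\frac\lambda{2n}\|w\|^2\quad(j\ne i).
\]
The condition number is again $\kappa$, and $nF=\phi$.

If $T\le nk/50$, then $f_i$ receives fewer than $k$ calls with probability at least $0.98$. By (\ref{eq:init}), (\ref{eq:lucky}) and (\ref{eq:ratio}), the algorithm fails with probability at least $0.9$. Conversely, the method of \cite{AZ18} chooses its indices obliviously, and so does reading every $A_i$ in full.

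\begin{theorem}\label{thm:obl}
For $\kappa\ge c_2n$, the oracle complexity of quadratic finite sums with condition number $\kappa$, among algorithms whose indices are independent of the oracle's answers, is
\[
\Theta\big(\min\{nd,\sqrt{n\kappa}\ln(1/\epsilon)\}\big).
\]
\end{theorem}

Up to $nd$ calls, then, the lower bound for oblivious linear methods in \cite{AS16} needs only the obliviousness of the indices, and not the restrictions on the update rule.

\subsection{No Randomness, No Additive Complexity}\label{sec:det}

Finally, let $d\ge4$, and consider a deterministic algorithm that makes at most $nd/4$ calls. Fix $b\ne0$. We build the functions $f_i(w)=\frac12w^\top A_iw-b^\top w$ as the algorithm runs.

Call $i$ \emph{alive} if $f_i$ has received at most $d/2$ calls. Let $V_i$ be the span of its query points, and let $Y=\bigcap_{i\text{ alive}}V_i$. Some index always has at most $d/4$ calls, so $\dim Y\le d/4$.

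We maintain vectors $u_1,\dots,u_r$, with $r=\dim Y$, each assigned to one index. We answer with $A_i=\sum u_ju_j^\top$, the sum running over the vectors assigned to $i$. The invariant is:
\begin{enumerate}
\item[(a)] $b,u_1,\dots,u_r$ are linearly independent;
\item[(b)] no nonzero vector of $Y$ is orthogonal to all the $u_j$.
\end{enumerate}

Calls to indices that are not alive change nothing. Suppose an alive index $i$ is queried. Let $V$ be its span before the call, and let $Y'$ be the intersection after the call. Whether or not $i$ stays alive, $Y\subseteq Y'$ and $Y'\cap V=Y$.

Let $Z$ be the set of vectors in $Y'$ orthogonal to all the $u_j$. By (b), $\dim Z=\dim Y'-r$ and $Z\cap V=\{0\}$. Hence $\dim Z$ generic vectors of $V^\perp$ have no common nonzero orthogonal vector in $Z$. They also preserve (a), because $\dim V^\perp\ge d/2\ge\dim Y'+1$. We assign them to $i$ and then answer the call. They are orthogonal to $V$, so all earlier answers remain valid.

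At the end, add $\tau$ times the projection onto $V_i^\perp$ to $A_i$, for each alive $i$. No answer changes, and $\sum_iA_i\succ0$ by (b). By (a), some $z$ is orthogonal to all the $u_j$ and has $\ip bz\neq0$. So $F^*\to-\infty$ as $\tau\to0$, while $F(0)=0$ and $F(\hat w)$ stays bounded. The relative error of the output therefore tends to $1$.

\begin{theorem}\label{thm:det}
Let $d\ge4$. For every deterministic algorithm making at most $nd/4$ calls, there is a problem of the form (\ref{eq:quad}), with $F$ strongly convex, on which it does not find a $\frac12$-solution.
\end{theorem}

This is tight up to a constant factor, since $n(d+1)$ calls determine $F$.

\appendix
\section{Technical Lemmas}\label{app}

We use the following standard estimate twice. If $u$ is uniform on the unit sphere of a subspace of $\R^d$, and $y\neq0$ is a fixed vector in that subspace, then
\begin{align}\label{eq:sphere}
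\Prb\big(|\ip uy|\le t\|y\|\big)\le t\sqrt d .
\end{align}

\begin{lemma}\label{lem:deflate}
Given $C\succ0$, $\beta\in(0,1)$ and product access to $M\succeq0$, one can compute a matrix $N$ with $0\preceq N\preceq M$ such that $M-N\preceq C$ with probability at least $1-\beta$. The expected number of products is $O\big((1+d_C(M))\ln(2d/\beta)\big)$.
\end{lemma}

\begin{proof}
Replacing $M$ by $C^{-1/2}MC^{-1/2}$, we may assume that $C=I$. Let $q=\lceil\log_2(d^2/\beta)\rceil$. For $k=1,2,4,\dots$, draw a fresh $d\times k$ standard Gaussian matrix $G$ and form
\[
N=MG(G^\top MG)^+G^\top M=M^{1/2}PM^{1/2},
\]
where $P$ projects onto the range of $Y=M^{1/2}G/\sqrt k$. Clearly $0\preceq N\preceq M$. Draw a uniform unit vector $u$, and accept $N$ if $\|(M-N)^qu\|\le2^{-q}$. One attempt costs $k+q$ products.

If $\|M-N\|\le1/2$, the attempt is accepted. In particular, this happens almost surely once $k\ge d$, so there are at most $d$ attempts. If $\|M-N\|>1$, then (\ref{eq:sphere}), applied to a top eigenvector, shows that it is accepted with probability at most $\sqrt d\,2^{-q}$. This proves correctness.

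For the cost, let $K=M(M+\frac14I)^{-1}$. Then $\|K\|\le1$ and $\tr K\le4d_I(M)$. The empirical covariance of $k$ independent $N(0,K)$ vectors satisfies \cite{KL17}
\[
\E\big\|K^{1/2}(GG^\top/k-I)K^{1/2}\big\|=O\Big(\sqrt{\|K\|\tr K/k}+\tr K/k\Big).
\]
So there is $k_0=O(1+d_I(M))$ such that, for $k\ge k_0$, this norm is at most $1/2$ with probability at least $3/4$. In that case $YY^\top+\frac14I\succeq\frac12(M+\frac14I)$. Therefore
\[
I-P\preceq\tfrac14\big(YY^\top+\tfrac14I\big)^{-1}\preceq\tfrac12\big(M+\tfrac14I\big)^{-1}.
\]
This gives $M-N\preceq\frac12K\preceq\frac12I$, and the attempt is accepted.

The attempts with $k<k_0$ cost $O(qk_0)$ in total. The later ones cost at most $\sum_{t\ge0}4^{-t}(2^{t+1}k_0+q)=O(k_0+q)$ in expectation.
\end{proof}

\begin{lemma}\label{lem:wishart}
Let $m\ge16$, $s\ge2$ and $1\le k\le m/2$. Let $\phi(x)=\frac12x^\top WW^\top x-x_1$, where $W$ is an $m\times(m+s)$ standard Gaussian matrix. Then $\E[\phi(0)-\phi^*]=1/(2(s-1))$. Any algorithm that outputs $\hat x$ after fewer than $k$ products with $WW^\top$ satisfies
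\[
\E\frac1{\phi(\hat x)-\phi^*}\le2(s+1)e^{14sk/m}.
\]
\end{lemma}

\begin{proof}
Write $\mathcal W_D$ for the law of $WW^\top$ when $W$ is $D\times(D+s)$. We use two classical facts \cite[Section 3.2]{M82} about $M\sim\mathcal W_D$. First, for fixed $r$, the variable $r^\top M^{-1}r$ has the law of $\|r\|^2/\chi^2_{s+1}$. This gives the first claim. Second, for a fixed unit vector $v$, in a basis that starts with $v$,
\[
M=\begin{pmatrix}y&\sqrt y\,g^\top\\ \sqrt y\,g&gg^\top+M'\end{pmatrix},
\]
where $y\sim\chi^2_{D+s}$, $g\sim N(0,I_{D-1})$ and $M'\sim\mathcal W_{D-1}$ are independent.

The product $Mv$ is equivalent to the pair $(y,g)$. Given this pair, later products with $M$ reduce to products with $M'$. Write $r=(\alpha,a)$ in the same basis. Minimizing $\frac12x^\top Mx-r^\top x$ over the first coordinate leaves, up to a constant, the quadratic with matrix $M'$ and linear term
\[
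r'=a-\alpha g/\sqrt y .
\]

Treat $\hat x$ as one more query. By linearity and padding, we may assume that there are exactly $k$ orthonormal queries and that their span $V$ contains $\hat x$. Iterating the reduction from $r_0=e_1$ gives
\[
\phi(\hat x)-\phi^*\ge\min_V\phi-\phi^*=\tfrac12r_k^\top M_k^{-1}r_k,
\]
where $M_k\sim\mathcal W_{m-k}$ is independent of $r_k$. By the first fact, the expectation to be bounded is at most $2(s+1)\,\E\|r_k\|^{-2}$.

We need the following inequality, for $g\sim N(0,I_p)$ with $p\ge5$:
\begin{align}\label{eq:inv}
\E\|a+tg\|^{-2}\le\frac1{\|a\|^2+(p-4)t^2}.
\end{align}
It is trivial for $t=0$. Otherwise, $\|a+tg\|^2/t^2$ is $\chi^2_{p+2J}$, where $J$ is Poisson with mean $\gamma/2$ and $\gamma=\|a\|^2/t^2$. Its inverse has mean $\omega=\E\frac1{p-2+2J}$. Now $\gamma\omega=\E\frac{2J}{p-4+2J}$ and $(p-4)\omega\le\E\frac{p-4}{p-4+2J}$. Adding the two proves (\ref{eq:inv}).

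Apply (\ref{eq:inv}) with $p=D-1$ and $t^2=\alpha^2/y$. The resulting bound is concave in $y$, so Jensen's inequality gives
\[
\E\|r'\|^{-2}\le\frac1{\|a\|^2+\alpha^2\frac{D-5}{D+s}}\le\Big(1+\frac{s+5}{D-5}\Big)\|r\|^{-2}.
\]
Throughout, $D-5\ge m/4$ and $s+5\le3.5s$. So each factor is at most $1+14s/m$, and $\E\|r_k\|^{-2}\le e^{14sk/m}$.
\end{proof}

\begin{lemma}\label{lem:anti}
In the setting of Section \ref{sec:eps}, fix a time and an index $j$. Let $V$ be a subspace determined by the algorithm's randomness and the answers received so far. Then
\[
\Prb\Big(\cG,\ \ \dim V+\dim V_j<d,\ \ \dist(x,V)<\nu^{-13}\dist(x,V_j)\Big)\le\nu^{-3}.
\]
\end{lemma}

\begin{proof}
Condition on the history, and assume that $\dim V+\dim V_j<d$. Draw $u$ uniformly from the unit sphere of $V_j^\perp$, independently of the matrices. Consider the conditions
\[
\text{(i)}\ \ |\ip ux|\ge\nu^{-4}\dist(x,V_j),\qquad\qquad\text{(ii)}\ \ \dist(H^{-1}u,V)\ge\nu^{-4}.
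\]

Fix matrices in $\cG$. By (\ref{eq:sphere}), condition (i) fails with probability at most $\nu^{-4}\sqrt d$. Counting dimensions, there is a unit vector $y\perp V$ with $H^{-1}y\in V_j^\perp$. We have $\dist(H^{-1}u,V)\ge|\ip u{H^{-1}y}|$ and $\|H^{-1}y\|\ge3/4$. So (ii) fails with probability at most $\frac43\nu^{-4}\sqrt d$.

Now let $\xi=u^\top G_ju$. Condition also on $u$, on $G_j-\xi uu^\top$, and on the other matrices. By fact ($*$) of Section \ref{sec:newton}, $\xi$ is still $N(0,2)$. Let $\Xi$ be the set of values of $\xi$ for which $\cG$, (i), (ii) and $\dist(x,V)<\nu^{-13}\dist(x,V_j)$ all hold.

Take $\xi,\xi'\in\Xi$, with corresponding pairs $(H,x)$ and $(H',x')$. Order them so that $D:=\dist(x,V_j)\ge\dist(x',V_j)$. Note that $D>0$. Since $H'-H=(\xi'-\xi)uu^\top/(n\nu)$,
\[
x'-x=-\frac{\xi'-\xi}{n\nu}\,\ip ux\,(H')^{-1}u .
\]
Taking distances to $V$ on both sides gives
\[
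2\nu^{-13}D\ge\frac{|\xi'-\xi|}{n\nu}\,\nu^{-8}D .
\]
So $\Xi$ has diameter at most $2n\nu^{-4}$. The density of $\xi$ is at most $1$, so the probability in the lemma is at most $(3\sqrt d+2n)\nu^{-4}\le\nu^{-3}$.
\end{proof}

\end{document}
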